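\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\jet}{\mathsf{j}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Stable collapse of Lagrangian necks]
{Stable collapse of asymmetric Lagrangian necks\\ evolving by mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Lagrangian submanifolds of $\C^n$, $n\geq2$, evolving by mean curvature flow. Assuming no symmetry and no curvature sign, we show that a neck close to $\mathbb S^1\times\R^{n-1}$ cannot pinch at an isolated point. It collapses onto a real-analytic isotropic submanifold of dimension $n-1$, at a time fixed by a symplectic area, and it becomes round at the optimal rate. We obtain a nonempty open set of closed Lagrangians whose first singularity is completely described. On this set the singularities are never isolated, in contrast to the generic behavior of hypersurfaces.
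\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns Lagrangian submanifolds of $\C^n$ moving by mean curvature flow (\textsc{mcf}), which preserves the Lagrangian condition \cite{Sm}. We determine what happens when such a submanifold contains a thin neck.

For hypersurfaces, much is known about necks. Gang, Knopf, and Sigal \cite{GKS} proved that certain asymmetric necks in $\R^3$ pinch and become round as they do so. A neck can also collapse along a whole curve, as a thin torus of revolution does, but Sun and Xue \cite{SX} showed that a small perturbation can turn this into an isolated singularity. Sz\'ekelyhidi \cite{Sz} proved that a generic closed surface has only spherical singularities and nondegenerate neckpinches at its first singular time, and these are isolated. See \cite{DHS} for finiteness of the singular set of generic flows. Without genericity, cylindrical singularities lie in Lipschitz submanifolds in any codimension \cite{CM1,CM2}, and the degenerate ones of a hypersurface flow lie in $C^{2,\alpha}$ submanifolds \cite{SWX}.

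Less is known for Lagrangians. Neves \cite{Ne} showed that singularities occur in every Hamiltonian isotopy class of embedded surfaces in a compact Calabi--Yau surface. Joyce \cite{Jo} emphasized the need to understand singularities that survive perturbation of the initial Lagrangian. Lotay, Schulze, and Sz\'ekelyhidi \cite{LSS} described neck pinches of zero-Maslov surfaces, given a hypothesis on the tangent flow. The Clifford torus is unstable even under Hamiltonian perturbations \cite{ELS}. The examples closest to ours are the products $\mathbb S^1\times L'$ and the special tori in round $3$-spheres that Castro, Lerma, and Miquel \cite{CLM} showed to collapse to circles. To our knowledge, the following questions have been open for every $n\geq2$.
\begin{itemize}
\item Is there an open set of closed Lagrangians whose first singularity can be identified?
\item Are the singularities of a generic Lagrangian flow isolated?
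\end{itemize}
We answer the first question positively and the second negatively. Our flows have nonzero Maslov class, and we make no claim about the zero-Maslov flows of the Thomas--Yau--Joyce program.

We take our strategy from \cite{GKS}. Orthogonality conditions split the solution into a slowly changing part and a fluctuation, and the spectral gap of the circle damps the angular modes of the fluctuation. In \cite{GKS}, discrete symmetries fix the axis of the neck. Here the axis is an unknown function of space and time. The main difference concerns the radial mode. Each cross-section of a hypersurface neck has its own extinction time, and the variation of that time produces the neckpinch profile. All cross-sections of a Lagrangian neck bound the same symplectic area, so they all have the same extinction time.

The proof is organized as two bootstrap machines. The first, built in Sections~\ref{First}--\ref{Linear}, controls solutions of a modified system on an infinite cylinder, uniformly up to the singular time. The second, built in Sections~\ref{Second}--\ref{Outer}, shows that the actual flow agrees with such a solution on a fixed region, whatever it does elsewhere. Section~\ref{Fine} gives analyticity and asymptotic roundness, and Section~\ref{Proofs} assembles the proofs.

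\begin{main}
Fix $n\geq2$, $R\geq1$, and $\delta_0>0$. Let $L_t$, $0\leq t<t_*$, satisfy the Main Assumptions of Section~\ref{Basic} for sufficiently small $\ve=\ve(n,R,\delta_0)$. Let $2\pi T$ be the symplectic area of a cross-section of the initial neck, and set $r(t):=\sqrt{2(T-t)}$. Then $t_*\leq T$, and the second fundamental form obeys $|A|\leq C(n)/r(t)$ on $L_t\cap B_R$.

If $t_*=T$, there is a real-analytic isotropic submanifold $\Sigma^{n-1}$, which is a graph of $C^1$ norm at most $\delta_0$ over the axis of the neck, with these properties.
\begin{enumerate}
\item In $B_R$, $L_t$ converges to $\Sigma$, and $\Sigma$ is the singular set at time $T$.
\item For $q\in\Sigma\cap B_R$, the rescalings $r(t)^{-1}(L_t-q)$ converge with multiplicity one to the round Lagrangian cylinder of radius one with axis $T_q\Sigma$. On compact sets the error in $C^2$ is $\mathcal O(\sqrt{T-t})$, uniformly in $q$.
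\end{enumerate}
\end{main}

Products of a small circle with a curved Lagrangian flow show that this rate is optimal. We call a singularity \emph{cylindrical} if one of its tangent flows is a round $\mathbb S^1\times\R^{n-1}$ of multiplicity one.

\begin{theorem}\label{Structure}
Let $q$ be a cylindrical singularity at the first singular time $T$ of a closed Lagrangian \textsc{mcf} in $\C^n$. Near $q$, the flow is of Type~I, the singular set is a real-analytic isotropic submanifold of dimension $n-1$, and all its points are cylindrical. Moreover, $2\pi T$ is the symplectic area of a loop of Maslov index two in $L_0$.
\end{theorem}

\begin{theorem}\label{Stability}
Let $M^n$ be closed and connected. Let $\mathcal U$ be the set of Lagrangian immersions $M\to\C^n$ whose flows have only cylindrical singularities at the first singular time.
\begin{enumerate}
\item Every flow starting in $\mathcal U$ collapses entirely onto a closed real-analytic isotropic submanifold $\Sigma^{n-1}$, and $M$ is a circle bundle over $\Sigma$.
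\item $\mathcal U$ is open among Lagrangian immersions in the smooth topology.
\item Let $\Sigma_0^{n-1}\subset\C^n$ be closed, connected, oriented, and isotropic, and let $M=\Sigma_0\times\mathbb S^1$. Then $\mathcal U$ contains embeddings whose singular sets are arbitrarily $C^1$-close to $\Sigma_0$.
\end{enumerate}
\end{theorem}

For example, every embedded closed curve in $\C^2$ is a $C^1$ limit of stable singular sets. Also, every Lagrangian near a product torus with a unique smallest radius collapses onto an analytic $(n-1)$-torus.

\section{Basic evolution equations}\label{Basic}

Put $k:=n-1$, and write points of $\C\times\C^k$ as $(z,x+iy)$ with $x,y\in\R^k$. The symplectic form is $\omega(u,v)=\Ima\sum\bar u_lv_l$. The \emph{symplectic area} of a loop is the integral over it of a primitive of $\omega$. Our model neck is $\mathcal C:=\{|z|=1,\ y=0\}$.

An immersed submanifold is \emph{$\ve$-close in $C^m$} to a cylinder in a ball if its entire part in that ball coincides, with multiplicity one, with a normal graph of $C^m$ norm at most $\ve$ over the cylinder.

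\medskip
\textbf{Main Assumptions.}
\begin{itemize}
\item[{[A1]}] $L_t$, $0\leq t<t_*$, is a smooth \textsc{mcf} of closed immersed Lagrangians in $\C^n$.
\item[{[A2]}] $L_0$ is $\ve$-close in $C^2$ to $\mathcal C$ in $B_{1/\ve}$.
\end{itemize}
\medskip

The cross-section $\{x=0\}$ of the initial neck has area $\pi(1+\mathcal O(\ve))$. After a harmless dilation, this area equals $\pi$. Until Section~\ref{Proofs}, we also translate time so that $T=0$. Thus
\[
r=\sqrt{-2t},\qquad r_j:=2^{-j},\qquad t_j:=-\tfrac12r_j^2,\qquad I_j:=[t_j,t_{j+1}],
\]
and [A2] holds at time $t_0$.

Let $\theta$ be the Lagrangian angle minus $\pi/2$. On $\mathcal C$, suitably oriented, this is the polar angle of $z$. We use the standard identities $H=i\nabla\theta$ and $\partial_t\theta=\Delta_{L_t}\theta$. Wherever $L_t$ is $C^2$-close to a translate of $r\mathcal C$ at scale $r$, the functions $(\theta,x)$ are coordinates. We then write the flow as
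\[
X(x,\theta,t)=\big(z(x,\theta,t),\,x+iy(x,\theta,t)\big).
\]
We call such a piece of the flow a \emph{tube} if its cross-sections $\{x=\text{const}\}$ are joined to the initial one by a continuous family of loops in the $L_t$.

Set $D_0:=r^{-1}\partial_\theta$ and $D_l:=\partial_{x_l}$ for $1\leq l\leq k$. Let $(G^{\alpha\beta})$ be the inverse of the matrix $(\langle D_\alpha X,D_\beta X\rangle)$.

\begin{lemma}\label{Constraints}
A tube evolves by
\begin{equation}\label{MCF}
\partial_tX=G^{\alpha\beta}D_\alpha D_\beta X,
\end{equation}
and it satisfies the constraints
\begin{gather}
\frac1{2\pi}\int_0^{2\pi}\Ima(\bar z\,\partial_\theta z)\,d\theta=r^2,\label{K1}\\
D_0y_l+\Ima\big(\overline{D_lz}\,D_0z\big)=0,\label{K2}\\
\Ima\Big(\overline{ie^{i\theta}}\,{\det}_\C(D_0X,\dots,D_kX)\Big)=0.\label{K3}
\end{gather}
\end{lemma}

\begin{proof}
In the normal parameterization, $X$, $x$, and $\theta$ all solve the heat equation of $L_t$. Writing the equation for $X$ in the coordinates $(\theta,x)$ therefore produces no first-order terms, which gives \eqref{MCF}. Equation~\eqref{K2} says that $\omega(D_lX,D_0X)=0$, and \eqref{K3} follows from the definition of $\theta$.

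Because $\omega$ vanishes on $L_t$, homotopic loops in $L_t$ have equal areas. A loop moving with the flow changes its area at the rate $\oint\omega(H,\cdot)=-\oint d\theta$, which is $-2\pi$ for a cross-section. So every cross-section has area $\pi r^2$. Since $x$ is constant on it, only the $z$-plane contributes to that area. This is \eqref{K1}.
\end{proof}

\section{Implied evolution equations}

Let $\Pi_0$ and $\Pi_1$ be the orthogonal projections of $L^2(\mathbb S^1)$ onto the constants and onto the span of $\cos\theta,\sin\theta$. There is a unique decomposition
\begin{equation}\label{Split}
z=c+r(1+\rho+i\sigma)e^{i\theta},\qquad y=b+r\eta,\qquad \Pi_1\rho=0,\quad\Pi_0\eta=0,
\end{equation}
with $\rho,\sigma$ real and with $c\in\C$, $b\in\R^k$ independent of $\theta$. We call $\cc:=(c,b)$ the \emph{center}, $p:=\partial_x\cc$ the \emph{slope}, and $\phi:=(\rho,\eta,\sigma)$ the \emph{fluctuation}. We put
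\[
U:=(\cc,\phi),\quad \Box:=\partial_t-\Delta_x,\quad \widehat\nabla:=(r\partial_x,\partial_\theta),\quad
\jet:=(p,\,r\partial_xp,\,\phi,\,\widehat\nabla\phi,\,\widehat\nabla^2\phi).
\]
The letter $Q$ denotes any finite sum of terms $\Pi f(\theta,\jet)$. Here $f$ is analytic near $\jet=0$ and vanishes to second order there, and $\Pi$ is either the identity or an integral operator in $\theta$ whose kernel is a trigonometric polynomial. Such terms are local in $(x,t)$.

\begin{lemma}\label{SystemLemma}
There are terms $Q_1,\dots,Q_4$, depending only on $n$, such that every tube with $\jet$ small satisfies
\begin{equation}\label{System}
\begin{aligned}
r\Box\cc&=Q_1,\\
r^2\Box\rho&=(\partial_\theta^2+2-4\Pi_0)\rho+Q_2,\\
r^2\Box\eta&=(\partial_\theta^2+1-2\Pi_1)\eta+2\Ima(e^{-i\theta}\partial_xc)+Q_3,\\
r^2\Box\sigma&=(\partial_\theta^2-2)\sigma+4\partial_\theta\rho-2\dv_x(b+r\eta)+Q_4.
\end{aligned}
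\end{equation}
Moreover, $Q_1$ is independent of $\theta$, $\Pi_1Q_2=0$, and $\Pi_0Q_3=0$.
\end{lemma}

\begin{proof}
Differentiating \eqref{Split} gives
\begin{align*}
D_0z&=ie^{i\theta}\big[1+\rho+\sigma_\theta+i(\sigma-\rho_\theta)\big],& D_0y&=\eta_\theta,\\
D_lz&=\partial_lc+re^{i\theta}\partial_l(\rho+i\sigma),& D_ly&=\partial_l(b+r\eta),
\end{align*}
and
\[
rD_0^2z=e^{i\theta}\big[-1-\rho-2\sigma_\theta+\rho_{\theta\theta}+i(\sigma_{\theta\theta}-\sigma+2\rho_\theta)\big].
\]
Thus $G^{\alpha\beta}=\delta^{\alpha\beta}+\mathcal O(\jet)$ and $G^{00}=1-2(\rho+\sigma_\theta)+Q$. Apart from $rD_0^2z$, all components of $rD_\alpha D_\beta X$ are linear in $\jet$. Since $r\partial_tr=-1$, equation~\eqref{MCF} becomes
\begin{align*}
e^{-i\theta}r\Box c+r^2\Box(\rho+i\sigma)&=\rho_{\theta\theta}+2\rho+i(\sigma_{\theta\theta}+2\rho_\theta)+Q,\\
r\Box b+r^2\Box\eta&=\eta_{\theta\theta}+\eta+Q.
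\end{align*}
Apply $\Pi_1$ to the real part of the first equation and $\Pi_0$ to the second. This gives $r\Box\cc=Q_1$ and leaves
\begin{equation}\label{Undamped}
\begin{gathered}
r^2\Box\rho=\rho_{\theta\theta}+2\rho+Q,\qquad r^2\Box\eta=\eta_{\theta\theta}+\eta+Q,\\
r^2\Box\sigma=\sigma_{\theta\theta}+2\rho_\theta+Q,
\end{gathered}
\end{equation}
where the first two terms $Q$ are annihilated by $\Pi_1$ and $\Pi_0$, respectively.

Next we expand the constraints. The center drops out of \eqref{K1}, which reads
\[
\Pi_0\rho+\tfrac12\Pi_0(\rho^2+\sigma^2+\rho\sigma_\theta-\sigma\rho_\theta)=0.
\]
Equation~\eqref{K2} reads $\eta_\theta+\Rea(e^{-i\theta}\partial_xc)+r\partial_x\rho=Q$. Applying $-\partial_\theta\Pi_1$ yields
\[
\Pi_1\eta-\Ima(e^{-i\theta}\partial_xc)+\Pi_1Q=0.
\]
Equation~\eqref{K3} reads
\[
\sigma-\rho_\theta+\dv_x(b+r\eta)+Q=0.
\]
Subtract $4$, $2$, and $2$ times these three vanishing expressions from the respective right-hand sides of \eqref{Undamped}. The result is \eqref{System}.
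\end{proof}

\begin{remark}\label{Gap}
The first operators on the right-hand sides of the last three equations in \eqref{System} are self-adjoint. On the subspaces specified in \eqref{Split}, their spectra lie in $(-\infty,-2]$. The other linear terms are triangular for the ordering $\cc,\rho,\eta,\sigma$. Before the subtraction, $\Pi_0\rho$ had eigenvalue $+2$, and only the area constraint removes this instability. Adding constraints to an equation in order to stabilize it is a device from numerical relativity \cite{BFHR}.
\end{remark}

We write \eqref{System} as $\mathcal P(U):=\mathcal LU-\mathcal Q(U)=0$, with $\mathcal L$ linear and $\mathcal Q=(Q_1,\dots,Q_4)$. From now on we also consider solutions of $\mathcal P(U)=F$ that do not come from Lagrangians. Both $U$ and $F$ are always subject to the orthogonality conditions in \eqref{Split}, and their first components are independent of $\theta$.

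\section{The first bootstrap machine}\label{First}

\subsection{Input}
Let $|f|_{m,j}$ be the parabolic H\"older norm of order $m+\frac12$ of the rescaled function $f(r_jx,\theta,r_j^2t)$ on $\R^k\times\mathbb S^1\times I_0$. It measures $f$ on $I_j$. For functions on the time interval $[t_1,t_J]$, or on $[t_1,0)$ if $J=\infty$, define
\[
\|f\|_m:=\sup_{1\leq j<J}\big(|f|_{m,j}+r_j^{1/2}|\partial_xf|_{m,j}\big).
\]
The norm $\|\cdot\|_0$ defines a Banach algebra. Its elements may jump at the times $t_j$. For $U$ continuous in time, define
\[
\|U\|:=\sup|\cc(\cdot,t_1)|+\|r\partial_t\cc\|_0+\|p\|_1+\|\phi\|_2.
\]
Then $\|\jet\|_0\leq C\|U\|$. Also $\sup|\cc|\leq C\|U\|$, because $\int dt/r<\infty$.

The input consists of initial data $U_1$ on $\R^k\times\mathbb S^1$ and a source $F$. We measure their size by
\[
\mathfrak d:=\|U_1\|_{C^{3,1/2}}+\|F\|_0.
\]

\subsection{Output}
\begin{theorem}\label{Global}
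There are constants $\delta_*,C_*>0$, depending only on $n$, with the following property. If $C_*\mathfrak d\leq\delta_*$, then the problem $\mathcal P(U)=F$, $U(t_1)=U_1$ has exactly one solution with $\|U\|\leq\delta_*$. This solution satisfies $\|U\|\leq C_*\mathfrak d$.
\end{theorem}

\subsection{Structure}
The theorem follows from a linear estimate, which we prove in the next section.

\begin{proposition}\label{LinearEstimate}
The problem $\mathcal LU=F$, $U(t_1)=U_1$ has a unique solution of finite norm, and $\|U\|\leq\frac12C_*\mathfrak d$ with $C_*=C_*(n)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Global}]
By the algebra property, $\mathcal Q$ is analytic near zero, and
\[
\|\mathcal Q(U)-\mathcal Q(U')\|_0\leq C(\|U\|+\|U'\|)\|U-U'\|.
\]
Choose $\delta_*$ so small that $U\mapsto\mathcal L^{-1}(F+\mathcal Q(U),U_1)$ has Lipschitz constant at most $\frac14$ on the ball of radius $\delta_*$. For later use, we require this in the complexified space as well. The map preserves that ball, and its fixed point satisfies $\|U\|\leq\frac12C_*\mathfrak d+\frac14\|U\|$.
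\end{proof}

\section{Estimates to control the center and the fluctuation}\label{Linear}

\begin{proof}[Proof of Proposition~\ref{LinearEstimate}]
Existence and uniqueness on each $I_j$ follow from Schauder theory, applied to the four equations in order. It remains to show that the estimate is independent of $J$. We split each source into its restrictions to the intervals $I_h$, and we add up their contributions.

\smallskip
\textsc{(Step i)} The center solves $\Box\cc=r^{-1}F_1$, so $\Box p=r^{-1}\partial_xF_1$. The restriction of this source to $I_h$ has norm at most $Cr_h^{-3/2}\|F\|_0$. By the Schauder estimate at scale $r_h$, its contribution $p_h$ satisfies
\[
|p_h|_{2,h}\leq Cr_h^{1/2}\|F\|_0.
\]
Afterwards $p_h$ solves the heat equation, which preserves this bound on the H\"older norm at scale $r_h$. Passing to a smaller scale does not increase that norm. Hence for $j\geq h$,
\[
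|p_h|_{1,j}\leq Cr_h^{1/2}\|F\|_0,\qquad |\partial_xp_h|_{1,j}\leq Cr_h^{-1/2}\|F\|_0.
\]
The initial data contribute in the same way as the term $h=1$. Summing over $h\leq j$ gives $\|p\|_1\leq C\mathfrak d$. The equation $r\partial_t\cc=r\Delta_x\cc+F_1$ then gives $\|r\partial_t\cc\|_0\leq C\mathfrak d$.

\smallskip
\textsc{(Step ii)} Consider $r^2\Box f=\mathcal Mf+g$, where $\mathcal M$ is one of the three self-adjoint operators in Remark~\ref{Gap}. The propagator from time $t'$ to time $t$ is
\[
e^{(t-t')\Delta_x}\exp\Big(\mathcal M\log\frac{r(t')}{r(t)}\Big).
\]
Its norm on $L^\infty(\R^k;L^2(\mathbb S^1))$ is at most $(r(t)/r(t'))^2$.

Let $f_h$ be the contribution of $g|_{I_h}$. We claim that
\begin{equation}\label{Decay}
|f_h|_{2,j}\leq C4^{h-j}|g|_{0,h}\qquad(j\geq h).
\end{equation}
For $j\leq h+1$, this is the Schauder estimate at scale $r_h$. For larger $j$, use the propagator bound up to time $t_{j-1}$, followed by parabolic smoothing on $I_{j-1}\cup I_j$.

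The equation commutes with $\partial_x$, so \eqref{Decay} also holds for $\partial_xf_h$ and $\partial_xg$. Both sums $\sum_{h\leq j}4^{h-j}$ and $\sum_{h\leq j}4^{h-j}(r_j/r_h)^{1/2}$ are bounded. Therefore
\[
\|f\|_2\leq C\big(\|f(t_1)\|_{C^{3,1/2}}+\|g\|_0\big).
\]

\smallskip
\textsc{(Step iii)} Apply Step~ii to $\rho$, $\eta$, and $\sigma$ in turn. The additional sources are linear in $p$, $\partial_\theta\rho$, and $r\partial_x\eta$. Each has been bounded in $\|\cdot\|_0$ by the time it is needed.
\end{proof}

\section{The second bootstrap machine}\label{Second}

The flow $L_t$ is a tube only locally, and we know nothing about it at the ends of the neck. We shall construct a global solution $U$ that describes it on a slowly shrinking region. For a large constant $\Lambda$, define
\[
\ell_j:=R+4+8\Lambda\sum_{h\geq j}hr_h,\qquad O_j:=\{|x|<\ell_j,\ |(z,y)|<\ell_j\}.
\]
Thus $\ell_j-\ell_{j+1}=8\Lambda jr_j$ and $\ell_j\searrow R+4$.

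\subsection{Input}
At stage $j\geq1$, the input is a function $U$ on $[t_1,t_j]$ with the following properties.
\begin{itemize}
\item[{[C1]}] $\mathcal P(U)=F$, with $\|U(t_1)\|_{C^{3,1/2}}\leq\delta/2$, $\|F\|_0\leq\delta/2$, and $\|U\|\leq C_*\delta$.
\item[{[C2]}] $L_{t_1}\cap O_1$ is the tube described by $U(t_1)$. For $1\leq h<j$ and $t\in I_h$, the set $L_t\cap O_{h+1}$ is the tube described by $U(t)$, and $F=0$ for $|x|<\ell_{h+1}$.
\end{itemize}
All tubes are counted with multiplicity one. At stage $1$, only the conditions on $U(t_1)$ are present.

\subsection{Output}
\begin{theorem}\label{Induction}
For every sufficiently small $\delta$, one can choose $\Lambda$ and then $\ve$ so that the following holds under the Main Assumptions. If $t_*>t_1$, the input holds at stage $1$. If it holds at stage $j$ and $t_*>t_j$, then $|A|\leq C(n)/r$ on $L_t\cap O_{j+1}$ for $t\in I_j$, $t<t_*$. If also $t_*>t_{j+1}$, then $U$ extends so that the input holds at stage $j+1$.
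\end{theorem}

\subsection{Structure}
Pseudolocality first gives a rough bound for the flow on $I_j$. We then show that, away from the ends, the flow is exponentially close to a solution supplied by the first machine. Gluing the two creates only a tiny source. Alternating a rough extension step with an improvement step is familiar from \cite{CIM}.

The constants are chosen in the order $\delta',D,\ve',\delta,\Lambda,\ve$. The first three are introduced below and depend only on $n$.

\section{Estimates near the ends of the neck}\label{Outer}

\begin{proof}[Proof of Theorem~\ref{Induction}]
If $\ve$ is small, Lemma~\ref{Persistence} shows that $L_{t_1}$ is as close as we please to $r_1\mathcal C$, in $C^6$, in a ball containing $\{|x|,|(z,y)|\leq\ell_1+2\}$. Multiplying its center and fluctuation by a cutoff function of $x$ produces $U(t_1)$. Now assume the input at stage $j$.

\smallskip
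\textsc{(Step i)} We obtain the rough bound. Let $\ve'$ be given by Lemma~\ref{Persistence} for the shrinking unit circle on a time interval of length $t_2-t_0$, with
\[
R'=20n,\qquad m=6,\qquad t^\flat=t_1-t_0,
\]
and with a tolerance $\delta'$ to be fixed in Step~ii.

Let $|x_0|\leq\ell_j-2\Lambda jr_j$. Translate the center of the neck over $x_0$ at time $t_{j-1}$ to the origin, and dilate by $r_{j-1}^{-1}$. Suppose that $\Lambda\geq1/\ve'$ and that $\delta$ is small compared with $(\ve')^2$. Then [C1] and [C2] show that $L_{t_{j-1}}$ becomes $\ve'$-close in $C^2$ to $\mathcal C$ in $B_{1/\ve'}$. For $j=1$, we use [A2] instead. So for $t\in I_j$, $t<t_*$, the rescaled flow is $\delta'$-close in $C^6$ to the shrinking cylinder in $B_{20n}$.

Set
\[
O':=\{|x|<\ell_j-3\Lambda jr_j,\ |(z,y)|<\ell_{j+1}\}.
\]
For $\Lambda$ large, a point of $O'$ either lies within $10nr_{j-1}$ of the center over its own $x$-coordinate, or has distance at least $5nr_{j-1}$ from $L_{t_{j-1}}$. By the barrier \eqref{Barrier}, the flow never reaches points of the second kind. Hence $L_t\cap O'$ is a single tube for $t\in I_j$, $t<t_*$. Its cross-sections are joined to the earlier ones, since Lemma~\ref{Persistence} gives $C^1$ control at the intermediate times.

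This proves the curvature bound. Suppose from now on that $t_*>t_{j+1}$. The tube is described by a solution $V$ of $\mathcal P(V)=0$, with $V(t_j)=U(t_j)$ on its domain. At scale $r_j$, its jet $\jet$ and the $x$-derivatives of that jet have H\"older norms at most $C\delta'$.

\smallskip
\textsc{(Step ii)} We improve the bound. Extend $F$ by zero to $I_j$, and let $U'$ be the solution on $[t_1,t_{j+1}]$ given by Theorem~\ref{Global}. By uniqueness, $U'$ extends $U$. We may assume that $C_*\delta\leq\delta'$.

Rescale to $r_j=1$, which leaves \eqref{System} unchanged, and put $W:=V-U'$. Let $N(s)$ be the sum of the parabolic H\"older norms of order $2+\frac12$ of $W$ and $\partial_xW$ over $\{|x|\leq s\}$. Here H\"older quotients are taken over distances at most one. The function $W$ vanishes initially and has bounded derivatives. So $N(s)\leq C$ throughout its domain.

Take $D\geq1$ and a cutoff $\chi(x)$ that equals one for $|x|\leq s$, is supported in $|x|<s+D$, and has derivatives of size $\mathcal O(1/D)$. Then
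\[
\mathcal L(\chi W)=\chi\big(\mathcal Q(V)-\mathcal Q(U')\big)+[\mathcal L,\chi]W.
\]
Because $\mathcal Q$ is quadratic and local in $x$, the right-hand side and its $x$-derivative have H\"older norms at most $C(\delta'+D^{-1})N(s+D)$. The Schauder estimate for $\mathcal L$ on one time interval gives
\[
N(s)\leq C(\delta'+D^{-1})N(s+D).
\]
Fix $\delta'$ and $D$ so that the coefficient is at most $\frac12$. In rescaled units, the set $\{|x|\leq\ell_{j+1}+r_j\}$ lies at distance at least $4\Lambda j$ from the boundary of the domain of $W$. Iterating the inequality shows that on this set,
\begin{equation}\label{Tiny}
N\leq C\,2^{-4\Lambda j/D}.
\end{equation}

\smallskip
\textsc{(Step iii)} We glue. In the original variables, let $\chi$ equal one for $|x|\leq\ell_{j+1}$ and be supported in $|x|<\ell_{j+1}+r_j$, with $|\partial_x^m\chi|\leq C_mr_j^{-m}$. On $I_j$, define
\[
U:=U'+\chi(V-U'),\qquad F:=\mathcal P(U).
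\]
This extension is continuous at $t_j$, respects the orthogonality conditions, and satisfies [C2].

By \eqref{Tiny}, both $\|U-U'\|$ and the norm of $F$ on $I_j$ are at most
\[
Cr_j^{-1/2}\,2^{-4\Lambda j/D}.
\]
For $\Lambda$ large, this is at most $\delta/2$ for every $j\geq1$. If $(C_*+1)\delta\leq\delta_*$, then $U$ lies in the uniqueness class of Theorem~\ref{Global}. That theorem restores the bound $\|U\|\leq C_*\delta$, so [C1] holds at stage $j+1$.
\end{proof}

\section{Analyticity and asymptotic roundness}\label{Fine}

In this section, we assume that $t_*\geq0$. Theorem~\ref{Induction} then provides $U$ on $[t_1,0)$, with $\|U\|\leq C_*\delta$. For $|x|<R+4$, it describes the flow, and $F=0$ there.

\begin{proposition}\label{Analytic}
For $|x|\leq R+1$, the center converges to a real-analytic function $\cc_*(x)$ as $t\nearrow0$. On this set, for every $m$, the norms $|\partial_x^m\phi|_{2,j}$ and $|\partial_x^mp|_{1,j}$ are bounded independently of $j\geq2$.
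\end{proposition}

\begin{proof}
We use Angenent's parameter trick \cite{An}. Choose a smooth function $\psi(x,t)$, supported in $|x|<R+3$, with the following properties: it vanishes at $t=t_1$, it is independent of $t$ for $t\geq t_2$, and it equals one for $|x|\leq R+2$, $t\geq t_2$. For small $\mu\in\R^k$, put
\[
U^\mu(x,\theta,t):=U(x+\mu\psi(x,t),\theta,t).
\]
The change of variables moves no point of the support of $F$. So $U^\mu$ has the same initial data as $U$, and it solves
\begin{equation}\label{Mu}
\mathcal LU^\mu=F+\mathcal Q^\mu(U^\mu).
\end{equation}
Here $\mathcal L-\mathcal Q^\mu$ is obtained from $\mathcal P$ by the chain rule. Each $\partial_{x_l}$, and also $\partial_t$, is changed by a first-order operator in $x$ whose coefficients are smooth in $(x,t)$, rational in $\mu$, and of size $\mathcal O(|\mu|)$.

These coefficients, their derivatives, and the function $r$ all belong to the algebra defined by $\|\cdot\|_0$. Thus $\mathcal Q^\mu(U)$ is jointly holomorphic in $(U,\mu)$ in the complexified spaces, and it vanishes at $U=0$. The Lipschitz constant of $\mathcal Q^\mu-\mathcal Q$ is $\mathcal O(|\mu|)$.

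So for complex $|\mu|<\mu_0$, the map in the proof of Theorem~\ref{Global} still preserves the ball of radius $\delta_*$, and it contracts by the factor $\frac12$. Its fixed point is a bounded holomorphic function of $\mu$. For small real $\mu$, we have $\|U^\mu\|\leq\delta_*$, provided $\delta$ is small. By \eqref{Mu}, that fixed point is then $U^\mu$.

For $|x|\leq R+2$ and $t\geq t_2$, we have $U^\mu(x,\theta,t)=U(x+\mu,\theta,t)$. Cauchy's estimates in $\mu$ give the derivative bounds. Moreover, $\cc(\cdot,t)$ extends holomorphically to a fixed complex neighborhood of $\{|x|\leq R+1\}$, on which $|\partial_t\cc|\leq C/r$. Hence it converges uniformly there, and the limit is holomorphic.
\end{proof}

\begin{proposition}\label{Round}
Let $\Sigma$ be the graph of $\cc_*$ over $\{|x|<R+1\}$. Then $\Sigma$ is isotropic, and conclusion~(2) of the Main Theorem holds.
\end{proposition}

\begin{proof}
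By Proposition~\ref{Analytic}, each component of $\jet$ in which $r\partial_x$ acts on $p$ or $\phi$ is $\mathcal O(r)$ in the rescaled H\"older norm. Differentiating the center equation in $x$ gives $r\partial_tp=\mathcal O(1)$. In the variable $\tau:=-\log r$, for which $\partial_\tau=r^2\partial_t$, this says that $\partial_\tau p=\mathcal O(e^{-\tau})$. In particular, $p=\partial_x\cc_*+\mathcal O(r)$.

Fix $x$. The fluctuation solves a system on the circle,
\[
\partial_\tau\phi=\mathcal M\phi+\mathcal Bp+Q(p,\phi,\phi_\theta,\phi_{\theta\theta})+\mathcal O(e^{-\tau}).
\]
Here $\mathcal B$ is linear, and $\mathcal M$ is triangular, with the diagonal entries of Remark~\ref{Gap}. For $0\leq s\leq1$, let $w(\tau):=\phi(\tau+s)-\phi(\tau)$. Then $\partial_\tau w=\mathcal Mw+E$. On unit time intervals, the H\"older norms of orders $\frac12$ and $2+\frac12$ satisfy
\[
|E|_0\leq C\delta|w|_2+Ce^{-\tau}.
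\]
Apply estimate~\eqref{Decay} to the three components in turn. Its decay rate $e^{-2\tau}$ is faster than $e^{-\tau}$, so
\[
\sup e^\tau|w|_2\leq C+C\delta\sup e^\tau|w|_2
\]
on every finite interval. For $\delta$ small, it follows that $w=\mathcal O(e^{-\tau})$. Hence $\phi=\phi_*(x,\theta)+\mathcal O(r)$ in $C^2(\mathbb S^1)$, uniformly in $x$.

Consequently $r\partial_t\cc=Q_*(x)+\mathcal O(r)$ for some function $Q_*$. Integrating up to $t=0$ gives $\cc=\cc_*-rQ_*+\mathcal O(r^2)$.

Let $q\in\Sigma$ lie over $x_0$. These expansions show that
\[
r^{-1}\big(X(x_0+r\xi,\theta,t)-q\big)
\]
converges in $C^2$, at the rate $\mathcal O(r)$ for bounded $\xi$. The limit is invariant under translations along $T_q\Sigma$. Being the limit of the full family of rescalings, it is a self-shrinker.

So the limit equals $\Gamma\times T_q\Sigma$, where $\Gamma\subset(T_q\Sigma)^\perp$ is a closed shrinking curve that is $C^1$-close to a unit circle. The equation of a shrinking curve is a second-order \textsc{ode} that keeps $\Gamma$ in the span of its initial position and velocity. An embedded closed planar shrinker is a round circle \cite{AL}, here of radius one.

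The limit is Lagrangian. Hence $T_q\Sigma$ is isotropic, and the plane of $\Gamma$ is the complex line orthogonal to $T_q\Sigma\oplus iT_q\Sigma$.
\end{proof}

\section{Proof of the Main Theorem}\label{Proofs}

\begin{proof}[Proof of the Main Theorem]
Take $\delta$ small compared with $\delta_0$, and choose $\Lambda$ and $\ve$ by Theorem~\ref{Induction}. Lemma~\ref{Persistence} bounds the curvature up to time $t_1$. Theorem~\ref{Induction} then gives $|A|\leq C/r$ in $B_R$ for $t<\min\{t_*,T\}$.

If $t_*\geq T$, the induction never stops. In $B_R$, the flow is then a tube of radius $\mathcal O(r)$ about the graph $\Sigma$ of $\cc_*$. By Proposition~\ref{Round}, its curvature blows up at every point of $\Sigma\cap B_R$ as $t\nearrow T$. Hence $t_*=T$, and conclusion~(1) holds. Propositions~\ref{Analytic} and \ref{Round} give the remaining claims.
\end{proof}

We now return to the original time variable.

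\begin{proof}[Proof of Theorem~\ref{Structure}]
By White's local regularity theorem \cite{Wh}, convergence to a smooth tangent flow of multiplicity one is locally smooth. The limiting cylinder is Lagrangian, so it is a unitary image of the shrinking $\mathcal C$. Thus a rescaling of $L_t$ about $q$ satisfies [A2] at some time $t<T$.

The time predicted by the area of this neck is at least $T$. If it were larger, the Main Theorem would bound the curvature near $q$ up to time $T$. So the two times agree, and the Main Theorem describes the flow near $q$.

Finally, transport a cross-section back to time zero. It has $\oint d\theta=2\pi$, so its Maslov index is two. Its area decreases at the rate $2\pi$ and vanishes at time $T$.
\end{proof}

\begin{lemma}\label{Criterion}
Let $\ve$ be given by the Main Theorem with $R=10n$. Suppose that a closed connected Lagrangian $L_0$ is covered by finitely many balls $B(q_\nu,2s)$, and that each $s^{-1}(L_0-q_\nu)$ satisfies [A2] after a unitary rotation. Then $L_0\in\mathcal U$.
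\end{lemma}

\begin{proof}
Overlapping necks have homotopic cross-sections, when these are oriented by $d\theta$. Since $L_0$ is connected, all the necks predict the same time $T\leq s^2$. By \eqref{Barrier}, the flow stays within $\sqrt{2n}\,s$ of $L_0$ until that time, and hence inside the balls $B(q_\nu,10ns)$. The Main Theorem therefore bounds $|A|$ on all of $L_t$ by $C(T-t)^{-1/2}$. So the flow exists until time $T$, and all its singularities at that time are cylindrical.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Stability}]
(1) The singular set $\Sigma$ is compact and nonempty. By Theorem~\ref{Structure}, it is a closed analytic isotropic submanifold. For $t$ near $T$, the part of $L_t$ in a fixed small neighborhood of $\Sigma$ lies within $Cr(t)$ of $\Sigma$. This part is open and closed in $M$, so it is all of $L_t$. By conclusion~(2) of the Main Theorem, the nearest-point projection $L_t\to\Sigma$ is a submersion with circle fibers.

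(2) For $t$ near $T$, the same conclusion shows that $L_t$ satisfies the hypotheses of Lemma~\ref{Criterion} with room to spare. By continuous dependence on initial data, so does the time-$t$ slice of every nearby Lagrangian flow.

(3) Let $\mathcal N:=(T\Sigma_0\oplus iT\Sigma_0)^\perp$. This is a complex line bundle, and $\mathcal N\otimes\bigwedge^k(T\Sigma_0\otimes\C)$ is trivial. Since $\Sigma_0$ is oriented, $\mathcal N$ is trivial.

The isotropic neighborhood theorem \cite{We} now gives a symplectic embedding into $\C^n$ of a neighborhood of $\Sigma_0\times\{0\}$ in $T^*\Sigma_0\times\C$. It extends the inclusion of $\Sigma_0$, and its differential along $\Sigma_0$ maps $\C$ unitarily onto $\mathcal N$. Let $\Gamma\subset\C$ be any smooth embedded closed curve. For small $s$, the image $L^s$ of $\Sigma_0\times s\Gamma$ is an embedded Lagrangian.

As $s\to0$, the dilations of $L^s$ by $s^{-1}$ about points of $\Sigma_0$ converge smoothly to unitary images of $\Gamma\times\R^k$, uniformly in the point. Under curve shortening, $\Gamma$ shrinks to a round point \cite{GH,Gr}. Fix a time at which it is nearly round. By Lemma~\ref{Persistence} and \eqref{Barrier}, the flow of $L^s$ exists until the corresponding time, and it then satisfies the hypotheses of Lemma~\ref{Criterion}. Hence $L^s\in\mathcal U$ for small $s$.

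The axes of these necks are parallel to tangent spaces of $\Sigma_0$ and lie within $\mathcal O(s)$ of $\Sigma_0$. Locally, the singular set is a single graph of slope at most $\delta_0$ over each axis. So it is a normal graph over $\Sigma_0$ with $C^1$ norm $\mathcal O(\delta_0+s)$. Since $\delta_0$ is arbitrary, the proof is complete.
\end{proof}

\appendix
\section{Persistence of necks for a definite time}

For any closed $n$-dimensional \textsc{mcf} $M_t$ in Euclidean space, one has $(\partial_t-\Delta)|X-q|^2=-2n$. The maximum principle gives
\begin{equation}\label{Barrier}
\operatorname{dist}(q,M_t)^2\geq\operatorname{dist}(q,M_{t'})^2-2n(t-t')\qquad(t\geq t').
\end{equation}
We also use two theorems of Chen and Yin \cite{CY}, both valid in any codimension.
\begin{itemize}
\item \emph{Pseudolocality.} There is a dimensional constant $\kappa>0$ with the following property. Suppose that $q\in M_0$, and that in $B(q,s)$ the submanifold $M_0$ is a single graph with $|A|\leq1/s$. Then $|A|\leq1/(\kappa s)$ on $M_t\cap B(q,\kappa s)$ for $t\leq\kappa^2s^2$, as long as the flow exists.
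\item \emph{Uniqueness.} Two complete smooth flows with bounded second fundamental form and the same initial data coincide.
\end{itemize}

\begin{lemma}\label{Persistence}
Let $\Gamma_t\subset\C$, $0\leq t\leq t''$, be a smooth curve shortening flow of embedded closed curves, and put $Z_t:=\Gamma_t\times\R^k$. Given $\delta',R',m$, and $t^\flat>0$, there is $\ve'>0$ with the following property.

Let $M_t$ be a closed immersed \textsc{mcf} such that $M_0$ is $\ve'$-close in $C^2$ to $Z_0$ in $B_{1/\ve'}$. Then in $B_{R'}$, at all times $t\leq t''$ of its existence, $M_t$ has curvature bounded in terms of $n$ and the curves $\Gamma_t$ alone, and it is $\delta'$-close to $Z_t$ in $C^1$. For $t\geq t^\flat$, it is $\delta'$-close in $C^m$.
\end{lemma}

\begin{proof}
It suffices to treat a sequence of flows with $\ve'\to0$. Pseudolocality bounds their curvatures near $Z_0$ on a time interval $[0,s]$, where $s$ and the bound depend only on $n$ and the curves $\Gamma_t$. After decreasing $s$, inequality~\eqref{Barrier} keeps the flows out of the rest of any given compact set.

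By interior estimates, a subsequence converges locally with multiplicity one, in $C^1$ down to time zero and smoothly at positive times. The limit is a complete flow of bounded curvature starting from $Z_0$. It is smooth up to time zero by Schauder theory for local graphs, so uniqueness identifies it with $Z_t$.

We may now restart the argument at time $s$. Finitely many repetitions cover $[0,t'']$. If the flows stop earlier, the same bounds hold up to their final times.
\end{proof}

\end{document}
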